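\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\C}{\mathbb C}
\newcommand{\bk}{\mathbf k}
\newcommand{\bK}{\mathbf K}
\newcommand{\bJ}{\mathbf J}
\newcommand{\rQ}{\mathrm Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\m}{\mathfrak m}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
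\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sV}{\mathcal V}
\newcommand{\sX}{\mathcal X}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\Gr}{\mathcal{G}r}
\newcommand{\St}{\mathrm{St}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\xs}{\xrightarrow{\sim}}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title{Center of Lusztig's quantum group at a root of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the center of Lusztig's quantum group at a root of unity, and the center of its category of finite dimensional representations. Every central element lifts to the formal deformation in $q$, and the deformed center is cut out by explicit congruences. For the principal block we obtain an algebra isomorphism with the Weyl group invariants in the cohomology of an affine Springer fiber.
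\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction and notations}

\subsection{Main results}
Let $G$ be a simply connected almost simple complex group, with weight lattice $\Lambda$, root lattice $\rQ$, Weyl group $W$ and $d$ positive roots. Fix a root of unity $\zeta$ of odd order $l$. We assume that $l$ exceeds the Coxeter number and is prime to $e=|\Lambda/\rQ|$, and to $3$ in type $G_2$.

Soergel \cite{So} identified the center of the principal block of the BGG category with the cohomology of a flag variety. For the hybrid quantum group at $\zeta$, Situ \cite{Si} proved that the center of the category $\mathcal O$ is the completed cohomology of the $\zeta$-fixed locus $\Gr^\zeta$ in the dual affine Grassmannian. For the small quantum group $u_\zeta$, Bezrukavnikov--Boixeda Alvarez--Shan--Vasserot \cite{BBASV} proposed a model using an affine Springer fiber; see also \cite{BeL,LQ,BBMY}.

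This paper concerns Lusztig's quantum group $U_\zeta$ itself and its category $\rep_\C$ of finite dimensional modules of type $1$. Both centers are infinite dimensional, whereas the homomorphism $H^\bullet(\Gr^\zeta)\to Z(U_\zeta)$ of \cite[Thm B]{BBASV} has finite dimensional image. As far as we know, neither center was previously determined beyond $SL_2$. We compute both as algebras.

\subsubsection{Center of the category of representations}
Let $\bk=\C[\![\hbar]\!]$, and let $\rep_\bk$ be the deformation of $\rep_\C$ at $q=\zeta\exp(\hbar)$. An element $z\in Z(\rep_\bk)$ acts on the Weyl module of highest weight $\lambda$ by a scalar $z(\lambda+\rho)$. We extend $z$ to a $W$-invariant function on the set $\Lambda^{\rm reg}$ of regular weights. Put
$$\delta(\mu)=\prod_{\alpha>0}\big(q^{(\mu,\alpha)}-q^{-(\mu,\alpha)}\big),$$
and let $\varepsilon$ be the sign character. Let $\sZ$ be the set of $W$-invariant functions $z:\Lambda^{\rm reg}\to\bk$ such that
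\begin{equation}\label{eq:cong}
\sum_{w\in W}\varepsilon(w)\,p(w\rho)\,\delta(\nu+lw\rho)\,z(\nu+lw\rho)\ \in\ \hbar^{\,d-\deg p}\,\bk
\end{equation}
for all $\nu\in\Lambda$ and all homogeneous polynomials $p$ on $\Lambda\otimes\C$ of degree $<d$. Terms at singular weights are omitted, since $\delta$ vanishes there.

\begin{thmx}[Corollary \ref{cor:def} and Theorem \ref{thm:all}]\label{A}
We have $Z(\rep_\bk)=\sZ$, and specialization gives an algebra isomorphism
$$\sZ/\hbar\sZ\xs Z(\rep_\C).$$
\end{thmx}

\subsubsection{Center of principal block}
Let $\sF_j$ be the space of functions $z:\rQ\to\C$ satisfying
\begin{equation}\label{eq:filt}
\sum_{w\in W}\varepsilon(w)\,p(w\rho)\,z(\lambda+w\rho)=0\qquad\text{for all }\lambda\in\rho+\rQ\text{ and }\deg p<d-j .
\end{equation}
Thus $\sF_0\subset\dots\subset\sF_d=\Fun(\rQ,\C)$. Put $\gr\sF=\bigoplus_j\sF_j/\sF_{j-1}$.

Let $\check G$ be the simply connected group with coroot lattice $\rQ$, and let $\gamma=ts$, with $s$ regular in the Lie algebra of its maximal torus $\check T$. Denote by $\Fl_\gamma$ the affine Springer fiber of $\gamma$ in the affine flag variety of $\check G$. The group $W$ acts on its cohomology by monodromy, see \S\ref{ss:GKM}.

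\begin{thmx}[Theorem \ref{thm:princ}]\label{B}
We have $\sF_i\sF_j\subset\sF_{i+j}$. For the principal block $\rep^0_\C$ there are algebra isomorphisms
$$Z(\rep^0_\C)\ \simeq\ \gr\sF\ \simeq\ H^\bullet(\Fl_\gamma)^W,$$
and the second one takes $\sF_j/\sF_{j-1}$ to degree $2j$.
\end{thmx}

By \cite{ABG}, the block $\rep^0_\C$ is the category of Iwahori-constructible perverse sheaves on the affine Grassmannian. So Theorem \ref{B} is an affine counterpart of the theorem of Brundan \cite{Br} and Stroppel \cite{St} on parabolic category $\mathcal O$ and Springer fibers.

For $SL_2$ the space $\sF_0$ consists of the constants, and we recover the familiar center $\C\oplus\Fun(\mathbb Z,\C)/\C$, whose second summand has square zero. For $SL_3$ the space $\sF_1$ is spanned by $1$, the linear functions and $(\lambda,\lambda)$, while $\sF_2$ is defined by a single six-term difference equation.

\subsubsection{Center of the algebra $U_\zeta$}
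The ring $\C[G]^G$ acts on $Z(\rep_\C)$ by partial traces over Frobenius twists. Let $\m_0\subset\C[G]^G$ be the ideal of functions vanishing at $1$.

\begin{thmx}[Theorem \ref{thm:alg}]\label{C}
The center $Z(U_\zeta)$ is the subalgebra of $\sZ/\hbar\sZ$ of elements killed by a power of $\m_0$. Its summand at the trivial representation is the associated graded of the polynomial ring $\C[\Lambda\otimes\C]$, for the filtration \eqref{eq:filt}.
\end{thmx}

Theorems \ref{A} and \ref{C} cover all blocks. We construct a geometric model only for the principal block.

\subsection{Main steps of proof}
As in \cite{Si}, the difficulty is that centers need not commute with specialization. We pass to the cocenter $L$ of the category of projective modules. It is dual to the center and does commute with specialization, so the problem becomes that of ruling out $\hbar$-torsion in $L$.

\subsubsection{The deformed center}
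We first compute $L$ modulo torsion. Every endomorphism of $V\otimes\St$, where $\St$ is the Steinberg module, extends to the modules $V\otimes M$ with $M$ a Verma module. A trace computation in the spirit of \cite{Be} then expresses the answer through the ideals $J_k$ generated by the derivatives of the Weyl denominator.

\subsubsection{The principal block}
We introduce a module $\mathsf M$ by generators and relations, and prove two independent facts about it. First, $\mathsf M$ is the associated graded of the filtration $J_k$. This uses the paving of $\Fl_\gamma$ and the Cherednik algebra actions of Boixeda Alvarez--Losev \cite{BL}. Second, $\mathsf M$ surjects onto the cocenter of $\rep_\C^0$. This uses \cite{ABG} and a Cohen--Macaulay property of the kind found by Ginzburg \cite{Gi}. Together they produce a surjective endomorphism of a Noetherian module, which must be bijective.

\subsubsection{The remaining blocks}
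These are reduced to the principal block by translation functors, following the strategy of \cite[\S5]{Si}.

\subsection{Arrangement of the paper}
Section \ref{s2} collects known facts, and Section \ref{s3} computes the deformed center. Section \ref{s4} treats the affine Springer fiber. Theorem \ref{B} is proved in Section \ref{s5}, Theorem \ref{A} in Section \ref{s6}, and Theorem \ref{C} in Section \ref{s7}.

\subsection{Notations and conventions}
\subsubsection{Root data}
Fix $T\subset B\subset G$, with Lie algebras $\ft\subset\fb\subset\g$, and put $\n=[\fb,\fb]$. We identify $\ft$ with $\Lambda\otimes\C$ by the invariant form $(-,-)$ for which short roots have square length $2$. Coroots $\check\alpha$ are thus linear functions on $\ft$. Put $\pi=\prod_{\alpha>0}\check\alpha$.

Let $W_\af=W\ltimes\rQ$, and write $\tau_\lambda$ for the translation by $\lambda$. Let $\Xi$ be the set of $\omega\in\Lambda$ with $0\le\check\alpha(\omega+\rho)\le l$ for all $\alpha>0$.

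\subsubsection{Rings}
Let $\bK$ be the fraction field of $\bk$. We take $q^{1/e}=\zeta_e\exp(\hbar/e)$, where $\zeta_e^l=1$ and $\zeta_e^e=\zeta$. On the group algebra $\bk[\Lambda]$ we use the operators
$$\Alt=\sum_{w\in W}\varepsilon(w)w,\qquad (e^\lambda)^{[l]}=e^{l\lambda},\qquad p(\partial)e^\lambda=p(\lambda)e^\lambda\quad(p\in\C[\ft]).$$
Put $\Delta=\Alt(e^\rho)$. Let $J_k\subset\C[\Lambda]$ be the ideal generated by the $p(\partial)\Delta$ with $\deg p\le k$. Since $\Delta$ vanishes to order at most $d$ at each point of $T$, we have $J_d=\C[\Lambda]$. Put
$$\bJ=\sum_k\hbar^k\,\bk J_k\subset\bk[\Lambda].$$
This module is spanned by the elements $p(\hbar\partial)(e^\lambda\Delta)$, and $\bJ/\hbar\bJ=\gr J$. These ideals are $W$-stable and graded by $\Lambda/\rQ$. We write $J_k^\circ$ and $\bJ^\circ$ for their components supported on $\rQ$. By definition, $\sF_j$ is the annihilator of $J^\circ_{d-1-j}$.

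\section{Quantum groups and their representations}\label{s2}

\subsection{Quantum groups}
Let $\fU_\bk\subset U_\bk$ be the De Concini--Kac and Lusztig forms over $\bk$, with Cartan generators $K_\lambda$, $\lambda\in\Lambda$. We write $U_\zeta$ for the quotient of $U_\bk$ by $\hbar$ and the elements $K_\lambda^l-1$. The image of $\fU_\bk$ in $U_\zeta$ is $u_\zeta$. We use two standard facts.
\begin{enumerate}
\item[(U1)] Each $f\in\bk[T/W]$ defines a central element, which acts on a module of highest weight $\lambda$ by $f(q^{2(\lambda+\rho)})$. See \cite[\S2.2.1]{Si}.
\item[(U2)] Let $O$ be the image of the Drinfeld map $f\mapsto(f\otimes1)(R_{21}R)$ on matrix coefficients. It is an integrable submodule of $U_\bk$ for the adjoint action. It lies in $\fU_\bk$, because the divided powers in the $R$-matrix can be placed on the first leg. It maps onto $u_\zeta$, because $u_\zeta$ is factorizable \cite{Ly}.
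\end{enumerate}

\subsection{Representations}
For $R=\bk$ or $\C$, let $\rep_R$ be the category of integrable modules of type $1$ which are finitely generated over $R$, and let $\sP_R$ be its subcategory of projective objects. The Frobenius twist of a $G$-module $V$ is denoted by $V^{[l]}\in\rep_\C$. The following facts are in \cite{APW}.
\begin{enumerate}
\item[(R1)] There are enough projectives. They are the summands of the modules $V\otimes\St$, where $V$ is free over $R$ and $\St$ has highest weight $(l-1)\rho$. Projectives lift from $\C$ to $\bk$. Their Hom spaces are free and commute with specialization.
\item[(R2)] The specialization of $\St$ is simple over $u_\zeta$. Every projective is a direct sum of copies of $\St$ and of a module having no nonzero morphisms to or from $\St$.
\item[(R3)] There is a decomposition $\rep_R=\bigoplus_{\omega\in\Xi}\rep_R^\omega$. The Weyl module of highest weight $\lambda$ lies in $\rep_R^\omega$ if and only if $\lambda+\rho\in W(\omega+\rho+l\rQ)$.
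\end{enumerate}
Let $\mathsf T_0^\omega$ and $\mathsf T^0_\omega$ be the translation functors from and to the principal block. The category $\rep_\C$ is a full subcategory of the hybrid category $\mathcal O$, so \cite[Lem 4.1(3)]{Si} gives:
\begin{enumerate}
\item[(R4)] On $\rep_\C^\omega$, the functor $\mathsf T_0^\omega\mathsf T_\omega^0$ is a direct sum of a positive number of copies of the identity.
\end{enumerate}

\section{The deformed center}\label{s3}

\subsection{The cocenter}
Let $L$ be the quotient of $\bigoplus_{P\in\sP_\bk}\End(P)$ by the span of the elements $fg-gf$, for $f:P\to P'$ and $g:P'\to P$. It splits as $\bigoplus_\omega L^\omega$. By (R1), the cocenter of $\sP_\C$ is $L/\hbar L$.

The next lemma uses the modified trace of \cite{GKP,GR}.

\begin{lem}\label{lem:dual}
For $P\in\sP_\bk$ and $f\in\End(P)$, the scalar $\mathrm t(f)=\Tr(K_{2\rho}f)/\dim_q\St$ lies in $\bk$. The assignment $z\mapsto\mathrm t(z\,\cdot)$ is an isomorphism $Z(\rep_R)\xs\Hom_\bk(L,R)$ for $R=\bk,\C$.
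\end{lem}
\begin{proof}
For $P=V\otimes\St$, the scalar $\mathrm t(f)$ is the partial quantum trace of $f$ over $V$. It lies in $\End(\St)=\bk$. By adjunction, the pairing $\mathrm t(fg)$ between $\Hom(P,P')$ and $\Hom(P',P)$ becomes the composition
$$\Hom(\St,V^*\otimes P')\times\Hom(V^*\otimes P',\St)\to\End(\St).$$
This is perfect by (R2). Both statements pass to direct summands.

Hence an $R$-valued functional on $\bigoplus_P\End(P)$ has the form $\mathrm t(z_P\,\cdot)$ for a unique family $(z_P)$. It kills commutators exactly when the family is natural. Finally $Z(\sP_R)=Z(\rep_R)$.
\end{proof}

Define the character of an endomorphism by
$$\theta:L\to\bk[\Lambda]^W,\qquad\theta(f)=\sum_\mu\Tr(f|_{P_\mu})\,e^\mu,$$
and put $I=\theta(L)=\bigoplus_\omega I^\omega$. Over $\bK$ the category is semisimple, so $\ker\theta$ is the torsion submodule of $L$. The $\bk$-module $I$ is free.

Tensor product with a $\bk$-free module acts on $L$. This action is additive on short exact sequences, since these split after tensoring with a projective. So $L$ is a $\bk[\Lambda]^W$-module and $\theta$ is linear. On $L/\hbar L$, a character acts by tensoring with any $U_\zeta$-module having that character. We let $\C[G]^G$ act on $L/\hbar L$ through Frobenius twists.

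\subsection{Characters of endomorphisms}

\begin{prop}\label{prop:I}
We have
$$\Delta\cdot I=\Alt\big(\bk[\Lambda]\,\bJ^{[l]}\big)=\bigoplus_{\omega\in\Xi}\Alt\big(e^{\omega+\rho}(\bJ^\circ)^{[l]}\big).$$
In particular, $g\mapsto\Delta^{-1}\Alt(e^\rho g^{[l]})$ is an isomorphism $\bJ^\circ\xs I^0$.
\end{prop}
\begin{proof}
The second equality holds because $\Xi+\rho$ represents the $W$-orbits in $\Lambda/l\rQ$. The last assertion follows because the class of $\rho$ has trivial stabilizer. We prove the first equality.

\emph{Step 1. The inclusion $\subset$.}
It suffices to consider $f\in\End(V\otimes\St)$, which corresponds to a morphism $V^*\otimes V\to\End_\bk(\St)$. By (U2), (R2) and Nakayama's lemma, the map $O\to\End_\bk(\St)$ is onto. It splits, because $\End_\bk(\St)=\St\otimes\St^*$ is projective.

So $f$ comes from a morphism $V^*\otimes V\to O$. This gives an element $\phi\in\End_\bk(V)\otimes\fU_\bk$ which acts as a module endomorphism of $V\otimes M$, for every $M$ in the category $\mathcal O$ over $\bK$. Let $\theta_M$ be the generating series of its traces on weight spaces. It is additive in $M$.

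Let $M$ be the Verma module of highest weight $\mu-\rho$, and write
$$\Delta\,\theta_M=\sum_\nu p_\nu(\mu)\,e^{\mu+\nu}.$$
Only weights $\nu$ of $V$ occur, since $\phi$ preserves the filtration of $V\otimes M$ by highest weights. Since $\phi$ has coefficients in $\fU_\bk$, its matrix entries in a PBW basis are fixed $\bk$-linear combinations of the functions $\mu\mapsto q^{(\kappa,\mu)}$, $\kappa\in\Lambda$. The same then holds for $p_\nu$.

In the Grothendieck group, $\St$ is the alternating sum of the Verma modules with $\mu=lw\rho$. Therefore
$$\Delta\,\theta(f)=\sum_\nu e^\nu\sum_{w\in W}\varepsilon(w)\,p_\nu(lw\rho)\,e^{lw\rho}.$$
As $q^{(\kappa,lw\rho)}=\exp(\hbar l(\kappa,w\rho))$, each inner sum lies in $\bJ^{[l]}$. The left side is anti-invariant, so it lies in $\Alt(\bk[\Lambda]\bJ^{[l]})$.

\emph{Step 2. The inclusion $\supset$ for $\omega=0$.}
The ideal $I$ contains the character $\Delta^{[l]}/\Delta$ of $\St$. Hence $\Delta I$ contains
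$$\Big(\sum_we^{w(\rho+l\lambda)}\Big)\Delta^{[l]}=\Alt\big(e^\rho(e^\lambda\Delta)^{[l]}\big),\qquad\lambda\in\rho+\rQ.$$
Moreover $I$ is stable under the central elements (U1). In the coordinate $g$, such an element multiplies $e^\mu$ by $f(q^{2(\rho+l\mu)})$.

The map $T\to T/W$ is \'etale at $\zeta^{2\rho}$. So these functions of $\mu$ approximate any polynomial in $\hbar\mu$ to any order in $\hbar$. On a finite set of weights they form a finitely generated, hence closed, $\bk$-module. We thus obtain all the elements $g=p(\hbar\partial)(e^\lambda\Delta)$, and these span $\bJ^\circ$.

\emph{Step 3. The inclusion $\supset$ for any $\omega$.}
Multiply by the character of the Weyl module with extreme weight $\omega$, and project to the block $\omega$. Both operations preserve $I$. By \cite[II.7.7]{Ja}, their composition sends $\Alt(e^{\rho+l\mu})$ to $\Alt(e^{\omega+\rho+l\mu})$ for every $\mu\in\rQ$. Now apply Step 2.
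\end{proof}

\begin{cor}\label{cor:def}
We have $Z(\rep_\bk)=\sZ$. The map sending $z$ to the function $\lambda\mapsto z(\rho+l\lambda)$ identifies $Z(\rep^0_\bk)$ with $\prod_{j\ge0}\hbar^j\sF_j$. In particular $\sF_i\sF_j\subset\sF_{i+j}$, and $Z(\rep_\bk^0)/\hbar=\gr\sF$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:dual}, the center is the set of $\bk$-valued functionals on $I$. Suppose that $\Delta\theta(f)=\Alt(\sum c_\mu e^\mu)$. Weyl's dimension formula gives
$$\mathrm t(zf)=\delta(l\rho)^{-1}\sum_\mu c_\mu\,\delta(\mu)\,z(\mu),$$
and $\delta(l\rho)\in\hbar^d\bk^\times$. By Proposition \ref{prop:I}, integrality of this functional is condition \eqref{eq:cong}.

On the principal block, the condition says that the function $\lambda\mapsto(\delta z)(\rho+l\lambda)$ sends $\bJ^\circ$ to $\hbar^d\bk$. Equivalently, this function lies in $\prod_j\hbar^j\sF_j$. The latter module is stable under multiplication by power series in $\hbar\lambda$, since $\bJ^\circ$ is stable under $\hbar\partial$. Finally $\delta(\rho+l\lambda)$ is an invertible series of this kind, so the factor $\delta$ can be dropped.
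\end{proof}

\section{The affine Springer fiber}\label{s4}

\subsection{Equivariant homology}\label{ss:GKM}
Put $S_0=\C[\ft]$ and $S=S_0[\hbar]$. We write $y$ for the variable in $\ft$. An element $w=\tau_\lambda u\in W_\af$ acts by $w(y)=uy+\hbar\lambda$. Put
$$\Psi=\{\check\alpha,\ \check\alpha-\hbar\}_{\alpha>0},\qquad W_\alpha=\langle s_\alpha,\tau_\alpha\rangle,$$
and let $s_a\in W_\af$ be the reflection attached to $a\in\Psi$.

The space $\Fl_\gamma$ is paved by affine spaces \cite{GKM2}. Hence its equivariant homology is free, both for $\check T$ and for its product with loop rotation. The fixed points are indexed by $W_\af$. The one dimensional orbits of $\check T\times\mathbb G_m$ join $w$ to $ws_a$, for $a\in\Psi$. The locus fixed by $(\ker\check\alpha)^\circ\subset\check T$ is a union of chains of projective lines, with vertex sets $W_\alpha w$.

Localization therefore gives the following descriptions; see \cite{GKM1} and \cite[\S4]{BL}. In both of them, $(g_w)$ is a finitely supported family of rational functions indexed by $W_\af$.
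\begin{enumerate}
\item[(a)] The module $H_\bullet^{\check T\times\mathbb G_m}(\Fl_\gamma)$ consists of the families such that $g_w$ has only simple poles, along the hyperplanes $a\circ w^{-1}$ with $a\in\Psi$, and $g_w+g_{ws_a}$ is regular along $a\circ w^{-1}$.
\item[(b)] Its quotient by $\hbar$ is $H_\bullet^{\check T}(\Fl_\gamma)$. This consists of the families with only simple poles, along the hyperplanes $\check\alpha$, whose sum over each coset $W_\alpha w$ is regular along $\check\alpha$.
\end{enumerate}
The monodromy action of $v\in W$ on (b) is $(vg)_w=v(g_{v^{-1}w})$.

We change variables by $b_w=\varepsilon(w)\,g_w\circ w$. The module (a) becomes
$$\sB=\Big\{(b_w)\ \Big|\ b_w\in\Big(\prod_{a\in\Psi}a\Big)^{-1}S,\quad b_w+b_{ws_a}\text{ is regular along }a\text{ for all }a\in\Psi\Big\},$$
where the families are again finitely supported. Its quotient $\sB_0=\sB/\hbar\sB$ consists of the families in $\pi^{-1}S_0$ whose sum over each coset $wW_\alpha$ is regular along $\check\alpha$.

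From now on, $S$ acts on $\sB$ by multiplying all the $b_w$ by the same function. Comparing with (b), we see that $(b_w)\mapsto(b_{w^{-1}})$ is an isomorphism of $S_0$-modules
\begin{equation}\label{eq:flip}
\sB_0\xs H_\bullet^{\check T}(\Fl_\gamma).
\end{equation}
It matches the monodromy action with the action $(vb)_w=v(b_{wv})$. In particular $\sB_0$ is graded free over $S_0$. Hence $\sB$ is graded free over $S$.

\subsection{The module $\mathsf M$}
Put $A=\C[\rQ]\otimes S_0$, and define
$$\sV=\{v\in\ft\otimes A\mid\check\alpha(v)\in(\check\alpha,\,1-e^\alpha)\text{ for all }\alpha>0\},\qquad\mathsf M=A/\{(y,v)\mid v\in\sV\}.$$
The module $\sV$ contains the gradients of the $W$-invariant polynomials. So $\mathsf M$ is finitely generated over $\C[\rQ]$. It also contains $e^\rho\Delta\cdot\ft$, so $\mathsf M$ has generic rank one.

\begin{lem}\label{lem:M}
We have $\sB_0^W\simeq A$ and $(\sB_0/\ft^*\sB_0)^W\simeq\mathsf M$.
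\end{lem}
\begin{proof}
Let $E$ be a $W$-module. An invariant element $b\in E\otimes\sB_0$ is determined by
$$v=\pi\sum_\lambda b_{\tau_\lambda}e^\lambda\ \in\ E\otimes A.$$
By invariance, it is enough to impose regularity on the cosets $\tau_\lambda W_\alpha$. These conditions say that $(1-s_\alpha)v\in E\otimes(\check\alpha,1-e^\alpha)$, where $s_\alpha$ acts on $E$ only.

For $E=\C$ we get $A$, and for $E=\ft^*\simeq\ft$ we get $\sV$. The multiplication map $(\ft^*\otimes\sB_0)^W\to\sB_0^W$ is $v\mapsto(y,v)$.
\end{proof}

\subsection{Comparison with the ideals $J_k$}

\begin{prop}\label{prop:flat}
There is an isomorphism of $\C[\rQ]$-modules $\mathsf M\simeq\gr J^\circ$, and an isomorphism of graded algebras $\gr\sF\simeq H^\bullet(\Fl_\gamma)^W$.
\end{prop}
\begin{proof}
\emph{Step 1. Two commuting actions.}
These are parts of the Cherednik algebra actions of \cite{BL}. We verify what we need in our coordinates.

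Let $\sD_\hbar=\C[\rQ]\ltimes S$ be the Rees algebra of differential operators on $\operatorname{Spec}\C[\rQ]$. It acts on $\sB$ by
$$(e^\mu b)_w=b_{\tau_{-\mu}w},\qquad(\xi b)_w=(\xi\circ w)\,b_w\quad(\xi\in\ft^*).$$
For a simple reflection $s$ with coroot $\beta$, put $(sb)_w=s(b_{ws})$ and
$$\mathbf s\,b=\frac{\beta+\hbar}{\beta}\,sb-\frac{\hbar}{\beta}\,b .$$
We claim that $\mathbf s$ preserves $\sB$. The reflection $s$ permutes $\Psi\setminus\{\beta,\beta-\hbar\}$, so the conditions along these hyperplanes are preserved. Along $\beta-\hbar$, the family $sb$ is regular. Its pole along $\beta+\hbar$ is cancelled by the numerator.

Along $\beta$, the difference $(sb)_w-b_w$ is regular, so $\mathbf sb$ has at most a simple pole. Moreover $f=b_w+b_{ws}$ is regular along $\beta$, and hence so is
$$(\mathbf sb)_w+(\mathbf sb)_{ws}=s(f)+\hbar\,\frac{s(f)-f}{\beta}.$$
This proves the claim.

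The operators $\mathbf s$ and $S$ commute with $\sD_\hbar$. They define an action of the graded affine Hecke algebra $\sH$ of \cite{Lu}, with relation $\mathbf sf=s(f)\mathbf s+\hbar(s(f)-f)/\beta$. This algebra is free over $\C[\hbar]$, and $\sH/\hbar=S_0\rtimes W$. It has a character given by $\mathbf s\mapsto1$ and $f\mapsto f(-\hbar\rho)$.

\emph{Step 2. A flat deformation of $\mathsf M$.}
Use this character to form the graded $\sD_\hbar$-module $\sM=\C[\hbar]\otimes_\sH\sB$. By Lemma \ref{lem:M}, we have $\sM/\hbar\sM=\mathsf M$. Since $\sB_0$ is free over $S_0$,
$$\Tor_1^\sH(\C,\sB)=\Tor_1^{S_0\rtimes W}(\C,\sB_0)=0.$$
So $\sM$ has no $\hbar$-torsion.

Let $b^\circ\in\sB$ be the family supported on $W$ with $b^\circ_u=\varepsilon(u)/\pi$. It corresponds to $1\in A$. By the graded Nakayama lemma, it generates $\sM$ over $\sD_\hbar$.

\emph{Step 3. Identification of $\sM$.}
No element of $\Psi$ vanishes at $y=-\hbar\rho$. So we may define
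$$\sigma:\sB\to\C[\hbar^{\pm1}][\rQ],\qquad\sigma(b)=\sum_{w=\tau_\lambda u}b_w(-\hbar\rho)\,e^{\lambda+\rho-u\rho}.$$
It is $\sD_\hbar$-linear if $\xi$ acts on $e^\mu$ by $\hbar\,\xi(\mu-\rho)$.

We check that $\sigma(\mathbf sb)=\sigma(b)$. Put $a=\beta-\hbar$ and $r_w=\hbar^{-1}(ab_w)(-\hbar s\rho)$. Then
$$(\mathbf sb)_w(-\hbar\rho)=b_w(-\hbar\rho)+r_{ws}.$$
The point $-\hbar s\rho$ lies on the hyperplane $a$ and on no other hyperplane of $\Psi$. Hence $r_w+r_{ws_a}=0$. The terms $r_w$ and $r_{ws_a}$ occur with the same exponent, because $s_a$ fixes this point. So they cancel, and $\sigma$ factors through $\sM$.

The element $\sigma(b^\circ)$ is a nonzero multiple of $\hbar^{-d}e^\rho\Delta$. Therefore
\begin{equation}\label{eq:sigma}
\sigma(\sM)=\hbar^{-d}\bigoplus_k\hbar^kJ_k^\circ .
\end{equation}
The $D$-module $\sM/(\hbar-1)\sM$ has a filtration with associated graded $\mathsf M$. So it is coherent over $\C[\rQ]$, hence locally free, and its rank is one. A nonzero map from it to $\C[\rQ]$ is thus injective. As $\sM$ is graded and has no $\hbar$-torsion, $\sigma$ is injective on $\sM$. Reducing \eqref{eq:sigma} modulo $\hbar$ gives $\mathsf M\simeq\gr J^\circ$.

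\emph{Step 4. The product.}
Let $\sC$ be the graded $S$-dual of $\sB$, for the pairing $\sum_w\phi_wb_w$. By the definition of $\sB$, it consists of the families $(\phi_w)$ in $S$, of bounded degree, with $\phi_w\equiv\phi_{ws_a}\bmod a$. So $\sC$ is an algebra under the pointwise product. By \eqref{eq:flip} and freeness, $\sC/\hbar\sC\simeq H^\bullet_{\check T}(\Fl_\gamma)$ as algebras.

Specialize $\sB$ at $y=-\hbar\rho$ to get a free $\C[\hbar]$-module $\sN$. After inverting $\hbar$, it has the fixed points as a basis. Its graded dual $\sN^\vee$ is the corresponding specialization of $\sC$. Hence $\sN^\vee$ is a subalgebra of $\Fun(W_\af,\C[\hbar])$, and $\sN^\vee/\hbar\simeq H^\bullet(\Fl_\gamma)$ as algebras.

By \eqref{eq:sigma}, the graded dual of the quotient $\sM$ of $\sN$ is $\bigoplus_j\hbar^j\sF_j$. Its inclusion into $\sN^\vee$ is the pullback of functions along $\tau_\lambda u\mapsto\lambda+\rho-u\rho$, so it is multiplicative. Modulo $\hbar$, this inclusion is dual to the projection of $H_\bullet(\Fl_\gamma)$ onto its $W$-coinvariants. It therefore identifies $\gr\sF$ with the subalgebra $H^\bullet(\Fl_\gamma)^W$.
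\end{proof}

\section{Center of principal block}\label{s5}

All weights of the principal block lie in $\rQ$. In this section we therefore replace $G$, $B$, $T$ by their adjoint quotients. Thus $A=\C[T\times\ft]$ and $\C[G]^G=\C[\rQ]^W$. Our aim is the following bound.

\begin{prop}\label{prop:bound}
There is a surjection of $\C[G]^G$-modules $\mathsf M\to L^0/\hbar L^0$.
\end{prop}

\subsection{The Arkhipov--Bezrukavnikov--Ginzburg equivalence}
Consider the derived stack
$$\fY=[\fb/B]\times_{[\g/G]}[0/G].$$
Coherent complexes on $\fY$ are $B$-equivariant dg modules with finite dimensional cohomology over the exterior algebra on $\n$, placed in degree $-1$. The induction and formality theorems of \cite[\S3]{ABG} give the following; see also \cite{HKS,BeL}.

\begin{thm}[\cite{ABG}]\label{thm:ABG}
There is an equivalence of triangulated categories $D^b\rep_\C^0\simeq D^b\mathrm{Coh}(\fY)$. For every $G$-module $V$, it intertwines tensoring by $V^{[l]}$ with tensoring by $V$.
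\end{thm}

\begin{lem}\label{lem:perf}
This equivalence identifies $K^b(\sP^0_\C)$ with the perfect complexes on $\fY$.
\end{lem}
\begin{proof}
We show that both subcategories consist of the objects $M$ such that, for each $N$, the space
$$\bigoplus_V\Hom(M,N\otimes V[i])\otimes V^*$$
vanishes for $i\gg0$. Here $V$ runs over the simple $G$-modules, twisted by Frobenius on the quantum side. Objects of both subcategories clearly have this property.

On the quantum side, the space is $\Ext^i_{u_\zeta}(M,N)$. Every simple module is the tensor product of a Frobenius twist with one of finitely many restricted simple modules. So the property gives a uniform bound on the Ext groups from $M$ to simple modules. Hence $M$ has finite projective dimension.

On the coherent side, write $\fY=[Y/G]$, where $Y$ is a derived thickening of $G/B$. The space is $\Ext^i_Y(M,N)$. Let $N$ run over finitely many equivariant line bundles on $G/B$ which generate its derived category. We find that the derived restriction of $M$ to $G/B$ is bounded. Hence $M$ is perfect.
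\end{proof}

\subsection{Loop spaces}
Consider the following Koszul complexes of the function $(b,x)\mapsto\Ad_bx-x$, placed in nonpositive degrees, and induce them to $G$:
\begin{align*}
\sG&=R\Ind_B^G\big(\C[B\times\fb]\otimes\wedge^\bullet\fb^*\big),\\
\sX&=R\Ind_B^G\big(\C[B\times\fb]\otimes\wedge^\bullet\n^*\big),\\
\sS&=R\Ind_B^G\big(\C[B\times\n]\otimes\wedge^\bullet\n^*\big).
\end{align*}
They are bounded coherent complexes on $G\times\g$, nonnegatively graded by dilations of $\g$. The first describes the derived loop space of $[\fb/B]$, and the second its loop space relative to $\ft$. Since $\Ad_bx-x\in\n$, we have
\begin{equation}\label{eq:GXS}
\sX=\sG\otimes^L_{\wedge^\bullet\ft^*}\C,\qquad\sS=\sX\otimes^L_{\C[\ft]}\C .
\end{equation}

The complex $\sX$ is a group version of the complex studied by Ginzburg \cite{Gi}, and $\sS$ is a version of the coherent Springer sheaf of \cite{BCHN}. Their concentration in degree zero is known in closely related settings \cite{Gi,Pr}. We deduce it from the existence of projective modules, by the duality argument used in that subject.

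\begin{lem}\label{lem:CM}
The complex $\sX$ is concentrated in degree zero and is free over $\C[\ft]$. Moreover $\sX^G=A$, and there is an isomorphism of $\C[G]^G$-modules
$$L^0/\hbar L^0\simeq\operatorname{coker}\big((\g^*\otimes\sX)^G\to\sX^G\big).$$
\end{lem}
\begin{proof}
\emph{Step 1. Hochschild homology.}
The Hochschild homology of the perfect complexes on $\fY$, with coefficients in the functor $-\otimes V$, is the space of sections of $V$ on the derived loop space of $\fY$; see \cite{BFN}. Forming loop spaces commutes with fiber products. So this homology equals
\begin{equation}\label{eq:HH}
\big(V\otimes\sG\otimes^L_{\mathcal A}\C[G]\big)^G,\qquad\text{where }\mathcal A=\C[G\times\g]\otimes\wedge^\bullet\g^*
\end{equation}
is the Koszul complex of $\Ad_gx-x$.

By Lemma \ref{lem:perf}, the same homology is computed by the additive category $\sP_\C^0$, which is stable under tensoring by $V^{[l]}$. Hence \eqref{eq:HH} lies in cohomological degrees $\le0$ for every $V$. For $V=\C$ its zeroth cohomology is $L^0/\hbar L^0$, and tensoring by a $G$-module acts on it as multiplication by its character.

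Let $H$ be the highest nonzero cohomology module of $\sG$. Then $\sG\otimes^L_{\mathcal A}\C[G]$ has cohomology $H/\g^*H$ in the same degree. This is nonzero by the graded Nakayama lemma. Therefore $\sG$ lies in degrees $\le0$.

By \eqref{eq:GXS}, the complexes $\sX$ and $\sS$ also lie in degrees $\le0$, and $H^0\sX=H^0\sG$. Taking $H^0$ in \eqref{eq:HH} gives the formula for $L^0/\hbar L^0$, with $H^0\sX$ in place of $\sX$.

\emph{Step 2. Duality.}
Put $n=\dim G$. The complex $\sS$ is the proper direct image of the Koszul complex of a section of the rank $d$ bundle with fiber $\n$ on $G\times^B(B\times\n)$. This smooth variety has dimension $n+d$, and its canonical bundle has fiber $\det\n^*$. Grothendieck duality therefore gives $\mathbb D\sS\simeq\sS[n]$.

The support of $\sS$ consists of pairs $(g,x)$ with $x$ nilpotent and $\Ad_gx=x$. It has dimension at most $n$, since there are finitely many nilpotent orbits. As $\sS$ lies in degrees $\le0$, its dual lies in degrees $\ge-n$. So $\sS$ is concentrated in degree zero. By \eqref{eq:GXS} and the graded Nakayama lemma, $\sX$ is concentrated in degree zero and is free over $\C[\ft]$.

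\emph{Step 3. Invariants.}
The cohomology of a $B$-module $M$ is computed by $(\wedge^\bullet\n^*\otimes M)^T$. All the $T$-weights of $\wedge^\bullet\n^*$, and of the complex defining $\sX$, are sums of negative roots. So only the weight zero part $\C[T\times\ft]$ contributes to $\sX^G$.
\end{proof}

\subsection{Covariants}
Identify $\g^*$ with $\g$ and put $E=(\g\otimes\sX)^G$. Restriction to $T\times\ft\subset B\times\fb$ defines an $A$-linear map $E\to\ft\otimes A$. Under it, the map $E\to A$ of Lemma \ref{lem:CM} becomes $v\mapsto(y,v)$. So Proposition \ref{prop:bound} follows from the next lemma.

\begin{lem}
The image of $E\to\ft\otimes A$ contains $\sV$.
\end{lem}
\begin{proof}
Over the regular locus of $\ft$, the stack $[\fb/B]$ coincides with $[\ft/T]$. So the map becomes an isomorphism after inverting $\pi$. By Lemma \ref{lem:CM}, the module $E$ is free over $\C[\ft]$. Hence it is the intersection in $E[\pi^{-1}]$ of the localizations $E_\alpha=E[\check\alpha/\pi]$, for $\alpha>0$. It suffices to show that $\sV\subset E_\alpha$.

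Let $B_\alpha\subset B$ be generated by $T$ and the root subgroup of $\alpha$, and let $\fb_\alpha$ be its Lie algebra. Where $\pi/\check\alpha$ is invertible, we have $[\fb/B]=[\fb_\alpha/B_\alpha]$. So every $B_\alpha$-equivariant regular map $B_\alpha\times\fb_\alpha\to\g$ defines an element of $E_\alpha$. We use three kinds of such maps:
\begin{enumerate}
\item the constant maps with value in $\ker\check\alpha\subset\ft$;
\item the map $(b,x)\mapsto x$;
\item the map which sends $b$ to its image $\left(\begin{smallmatrix}a&u\\0&1\end{smallmatrix}\right)$ in $B_\alpha/\ker(e^\alpha)$, and then takes the traceless part of this matrix in the subalgebra $\mathfrak{sl}_2\subset\g$ attached to $\alpha$.
\end{enumerate}
Their restrictions to $T\times\ft$ are the elements of $\ker\check\alpha$, the element $y$, and a nonzero multiple of $(1-e^\alpha)\alpha$. Over $A$, these generate all $v\in\ft\otimes A$ with $\check\alpha(v)\in(\check\alpha,1-e^\alpha)$.
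\end{proof}

\subsection{Center of $\rep_\C^0$}

\begin{thm}\label{thm:princ}
The map $L^0/\hbar L^0\to I^0/\hbar I^0$ is bijective. There are algebra isomorphisms
$$Z(\rep^0_\C)\simeq Z(\rep_\bk^0)/\hbar\simeq\gr\sF\simeq H^\bullet(\Fl_\gamma)^W.$$
\end{thm}
\begin{proof}
Propositions \ref{prop:bound}, \ref{prop:I} and \ref{prop:flat} give maps of $\C[\rQ]^W$-modules
$$\mathsf M\twoheadrightarrow L^0/\hbar L^0\twoheadrightarrow I^0/\hbar I^0\simeq\gr J^\circ\simeq\mathsf M.$$
The module $\mathsf M$ is Noetherian, so its surjective endomorphisms are bijective. Hence both surjections are isomorphisms.

Since $I^0$ is free, Lemma \ref{lem:dual} now gives
$$Z(\rep_\bk^0)/\hbar=\Hom(I^0/\hbar I^0,\C)=\Hom(L^0/\hbar L^0,\C)=Z(\rep_\C^0).$$
This identification is the specialization map, which is an algebra homomorphism. The other two isomorphisms are Corollary \ref{cor:def} and Proposition \ref{prop:flat}.
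\end{proof}

\section{Center of singular blocks}\label{s6}

We return to the simply connected group $G$. The argument below applies to every $\omega\in\Xi$, regular or not.

\begin{thm}\label{thm:all}
The map $L/\hbar L\to I/\hbar I$ is bijective, and specialization is an algebra isomorphism $\sZ/\hbar\sZ\xs Z(\rep_\C)$.
\end{thm}
\begin{proof}
Translation functors preserve projectives. So $\mathsf T_\omega^0$ induces a map $L^\omega\to L^0$, and hence a map $I^\omega\to I^0$ on the quotients by torsion. By (R4), the map $L^\omega/\hbar\to L^0/\hbar$ is injective, because its composition with the map induced by $\mathsf T_0^\omega$ is multiplication by a positive integer.

By Theorem \ref{thm:princ}, the composition
$$L^\omega/\hbar\to L^0/\hbar\to I^0/\hbar$$
is injective. It factors through the surjection $L^\omega/\hbar\to I^\omega/\hbar$, which is therefore bijective. The second assertion follows by duality, as in the proof of Theorem \ref{thm:princ}, together with Corollary \ref{cor:def}.
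\end{proof}

\section{Center of $U_\zeta$}\label{s7}

Let $\mathsf O$ be the Hopf algebra of matrix coefficients of $\rep_\C$. We use the following facts from \cite{DL}. The Frobenius map embeds $\C[G]$ in $\mathsf O$ as a central Hopf subalgebra, over which $\mathsf O$ is a finitely generated module. If $\m\subset\C[G]$ is the ideal of $1$, then $U_\zeta$ is the space of functionals on $\mathsf O$ which vanish on $\m^k\mathsf O$ for some $k$.

The center $Z(\rep_\C)$ is the space of conjugation invariant functionals on $\mathsf O$. Multiplication by the character of $V^{[l]}$ acts on it as the partial trace over $V^{[l]}$. Under Lemma \ref{lem:dual}, this action is dual to the action of $\C[G]^G$ on $L/\hbar L$. Indeed, for Weyl modules in place of $V^{[l]}$ this follows from the definition of $\mathrm t$, and both actions depend only on the class in the Grothendieck group.

\begin{thm}\label{thm:alg}
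An element of $Z(\rep_\C)$ lies in $U_\zeta$ if and only if it is killed by a power of $\m_0$. The summand of $Z(U_\zeta)$ at the trivial representation is $\gr\C[\ft]$, for the filtration $\sF_j\cap\C[\ft]$.
\end{thm}
\begin{proof}
\emph{Step 1. The criterion.}
Since $\m_0\subset\m$, the condition is necessary. Conversely, suppose that $z$ is killed by $\m_0^n$. Let $\sE$ be the space of $u_\zeta$-coinvariants of $\mathsf O/\m_0^n\mathsf O$ under conjugation. It is a $G$-equivariant finitely generated $\C[G]$-module, supported on the unipotent variety. So $\sE^G$ is finite dimensional. The functional $z$ factors through the projection $\sE\to\sE^G$.

By Krull's intersection theorem, the support of $\bigcap_k\m^k\sE$ does not contain $1$. This support is a closed $G$-stable subset of the unipotent variety, so it is empty. The decreasing subspaces $(\m^k\sE)^G$ of $\sE^G$ thus have zero intersection, and they vanish for $k\gg0$. Hence $z$ kills $\m^k\mathsf O$ for large $k$, and $z\in U_\zeta$.

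\emph{Step 2. The principal summand.}
The central character of the trivial module for the subalgebra (U1) cuts out the sum of the blocks whose shifted highest weights lie in $W(\rho+l\Lambda)$. By Proposition \ref{prop:I} and Theorem \ref{thm:all}, the cocenter of this sum is $\gr J$. The ring $\C[G]^G=\C[\Lambda]^W$ acts on it by multiplication.

A functional on $\gr J$ is killed by a power of $\m_0$ if and only if it is killed by a power of the ideal of $1\in T$. The functionals on $\C[\Lambda]$ with this property are the polynomial functions on $\Lambda$. By the Artin--Rees lemma, every functional with this property on an ideal of $\C[\Lambda]$ extends to a polynomial function. So these functionals on $\gr J$ form $\gr\C[\ft]$, where $\C[\ft]$ is filtered by the annihilators of the ideals $J_{d-1-j}$. By Zariski density of $\rQ$ in $\ft$, this is the filtration $\sF_j\cap\C[\ft]$.

Finally, as in the proof of Corollary \ref{cor:def}, a central element $z$ corresponds to the functional $\lambda\mapsto(\delta z)(\rho+l\lambda)$, up to a constant. The factor $\delta(\rho+l\lambda)$ reduces to a unit of $\gr\C[\ft]$. So $\delta z$ lies in $\gr\C[\ft]$ if and only if $z$ does, and this identifies the summand as an algebra.
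\end{proof}

\end{document}
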